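\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[title]{appendix}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\res}{\mathbin{\llcorner}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}

\begin{document}
\title{Topology of weak limits of $G$-bundles\\ via controlled classifying maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine how the topology of a sequence of principal $G$-bundles with connections over a closed $n$-manifold changes in the limit, assuming only that the curvatures are bounded in $L^{q/2}$ for some $2<q\le n$. In the critical case $q=n$, Sil proved that the topology is preserved when the energy densities are equiintegrable. Without this hypothesis, we show that the topology still stabilizes along a subsequence, that the limit differs from it by finitely many bundles over $S^n$, and that these obey an optimal energy inequality. For $q<n$ the topology stabilizes over the $\lfloor q\rfloor$-skeleton. It passes to the limit there if $q$ is not an integer. If $q$ is an integer, the loss is carried by a rectifiable set of codimension $q$ with multiplicities in $\pi_{q-1}(G)$, and there is a sharp energy threshold for any loss to occur. The proofs rest on a new estimate, which needs no smallness: every bundle with connection has a classifying map whose $W^{1,q}$ energy is bounded linearly by $1+\int|F_A|^{q/2}$.
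\end{abstract}

\section{Introduction}
The following data are fixed in the whole paper:
\begin{itemize}
\item a closed connected Riemannian manifold $M$ of dimension $n\ge3$,
\item a compact Lie group $G\subset O(d)$, possibly disconnected, with an invariant inner product on its Lie algebra $\mathfrak g$,
\item a real number $q$ with $2<q\le n$, and the integer $m=\lfloor q\rfloor$.
\end{itemize}
We study sequences of principal $G$-bundles with connections for which the energy
\[
YM_{q/2}(A)=\int_M|F_A|^{q/2}
\]
is bounded. The dimension is critical if $q=n$ and supercritical if $q<n$.

Call $(P,A)$ a \emph{Sobolev pair} if $P$ is a $W^{1,n}$ bundle and the connection satisfies $A\in L^n$, $dA\in L^{n/2}$. Using Coulomb gauges, Sil \cite{Sil1} attached to such a pair an isomorphism class $[P_A]$ of continuous bundles. His main result \cite[Theorem 32]{Sil1}, which improved a theorem of Rivi\`ere \cite{Riv}, concerns sequences with bounded $YM_{n/2}$. It assumes that $|F_{A^\nu}|^{n/2}$ is equiintegrable and that the trivializing covers have a common refinement. It concludes that, along a subsequence, the class is constant and equals the class of a weak limit.

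We remove both assumptions and compute the change of topology. For a $G$-bundle $Q$ over the round sphere $S^j$, $j\ge3$, put
\[
\cE_j(Q)=\inf_{A\text{ on }Q}\int_{S^j}|F_A|^{j/2},\qquad
e_j(G)=\inf\{\cE_j(Q):Q\text{ nontrivial}\}\in(0,\infty].
\]
For example, $e_4(SU(2))=8\pi^2$ in the usual normalization. We write $P\#_xQ$ for the result of grafting $Q$ into $P$ at the point $x$. Grafting and the convergence of pairs, which includes weak convergence of the curvatures, are defined in Section \ref{sec:prelim}.

\begin{theorem}[Topology in the limit: critical dimension]\label{thm:critical}
Let $(P^\nu,A^\nu)$ be Sobolev pairs with $\sup_\nu YM_{n/2}(A^\nu)<\infty$. Along a subsequence, the class $[P^\nu_{A^\nu}]$ is constant, the pairs converge to a Sobolev pair $(P^\infty,A^\infty)$, and $|F_{A^\nu}|^{n/2}dx$ converges to a measure $\mu$. Moreover, there are distinct points $x_1,\dots,x_l$, $l\ge0$, and nontrivial bundles $Q_1,\dots,Q_l$ over $S^n$ such that
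\begin{gather}
[P^\nu_{A^\nu}]=[P^\infty_{A^\infty}]\,\#_{x_1}Q_1\cdots\#_{x_l}Q_l,\label{eq:crit1}\\
\mu\ \ge\ |F_{A^\infty}|^{n/2}dx+\sum_{i=1}^l\cE_n(Q_i)\,\delta_{x_i}.\label{eq:crit2}
\end{gather}
In particular, the class passes to the limit if every atom of $\mu$ has mass less than $e_n(G)$.

Conversely, for any $(P^\infty,A^\infty)$, $x_i$ and $Q_i$, there is a sequence of smooth pairs converging to $(P^\infty,A^\infty)$ for which \eqref{eq:crit1} holds and \eqref{eq:crit2} is an equality.
\end{theorem}

Under equiintegrability $\mu$ has no atoms, and one recovers Sil's theorem (see Remark \ref{rem:coulomb}). If $\pi_{n-1}(G)=0$, the energy bound alone preserves the topology.

Theorem \ref{thm:critical} is one case of a result for the whole range $2<q\le n$. When $q<n$ the limit is only a \emph{weak pair}, whose bundle is given by a classifying map of class $W^{1,q}$. We fix a family of triangulations of $M$, depending on a parameter $t$, with $m$-skeleta $M^m_t$. For generic $t$, a weak bundle $P^\infty$ has a topological class $[P^\infty]_t$ over $M^m_t$ (Section \ref{sec:def}).

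\begin{theorem}[Topology in the limit: all exponents]\label{thm:main}
Let $(P^\nu,A^\nu)$ be Sobolev pairs with $\sup_\nu YM_{q/2}(A^\nu)<\infty$. Along a subsequence the following hold.
\begin{itemize}
\item[(i)] The pairs converge to a weak pair $(P^\infty,A^\infty)$, the measures $|F_{A^\nu}|^{q/2}dx$ converge to a measure $\mu$, and over the $m$-skeleton all the classes $[P^\nu_{A^\nu}]$ agree with a single bundle $P$.
\item[(ii)] If $q$ is not an integer, then $P|_{M^m_t}=[P^\infty]_t$ for generic $t$.
\item[(iii)] If $q=m$, there are a countably $\cH^{n-m}$-rectifiable Borel set $S\subset M$ and a Borel family of nontrivial bundles $Q_x$, $x\in S$, over the one-point compactifications of its normal spaces, such that
\begin{equation}\label{eq:energy}
\mu\ \ge\ |F_{A^\infty}|^{m/2}dx+\cE_m(Q_x)\,\cH^{n-m}\res S .
\end{equation}
For generic $t$, the skeleton $M^m_t$ meets $S$ transversally in a finite set and
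\begin{equation}\label{eq:top}
P|_{M^m_t}=[P^\infty]_t\mathop{\#}_{x\in S\cap M^m_t}Q_x .
\end{equation}
In particular $P|_{M^m_t}=[P^\infty]_t$ for generic $t$, unless $\mu\ge e_m(G)\,\cH^{n-m}\res S$ for a rectifiable set $S$ of positive measure.
\end{itemize}
\end{theorem}

For connected $G$, the data in (iii) form a co-oriented rectifiable chain with coefficients in $\pi_{m-1}(G)$, and \eqref{eq:energy} bounds its mass by the lost energy. In Section \ref{sec:sharp} we show that neither the constant $e_m(G)$ nor the dimension $m$ of the skeleton can be increased. For $q<n$ we do not determine which limits and chains can occur.

The source of compactness is the next estimate. Here $E=P\times_G\R^d$.

\begin{theorem}[Controlled classifying maps]\label{thm:class}
Let $N=2n+d$. For every Sobolev pair $(P,A)$ there is a fibrewise linear isometric map $\iota:E\to\R^N$ such that
\[
\int_M|\nabla_A\iota|^q\le C\Big(1+\int_M|F_A|^{q/2}\Big),\qquad C=C(M,G,q).
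\]
If $P$ is smooth, $\iota$ can be chosen smooth.
\end{theorem}

The left side controls both the $W^{1,q}$ energy of the classifying map $u$ defined by $\iota$ and the $L^q$ distance from $A$ to the connection induced by $u$. The latter connection has curvature at most $C|du|^2$. Thus the least value of $1+YM_{q/2}$ on a bundle is comparable to the least value of $1+\int|du|^q$ among its classifying maps. The estimate fails for $q=2$.

\paragraph{Earlier work.}
Convergence away from finitely many points in the critical dimension goes back to Uhlenbeck \cite{Uhl} and Sedlacek \cite{Sed}. Topological classes of Sobolev bundles were studied by Shevchishin \cite{Shev} and Isobe \cite{Iso1,Iso2}. For minimizing sequences, Hong, Tian and Yin \cite{HTY} obtained a connected sum decomposition in dimension four, and Gastel and Scheven \cite{GS} showed that the lower Chern classes are preserved for higher order functionals. The constancy of the class along a subsequence can also be derived from Chern--Weil theory and rational homotopy theory; the substance of our theorems is the construction of the limit and the comparison with it.

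In supercritical dimensions and for $q=4$, Tian \cite{Tian} proved that the concentration set of a sequence of Yang--Mills connections is rectifiable, and Petrache and Rivi\`ere \cite{PR} proved a compactness theorem for weak connections of bounded energy. Sil \cite[Theorem 4]{Sil2} showed, for $\sqrt n<q\le n$, that the topology over all of $M$ is stable if the scale invariant Morrey norms of the curvatures vanish uniformly on small balls. We assume no equation and no Morrey bound, and in this generality only the $m$-skeleton can be controlled.

We borrow several ideas. The universal connection is that of Narasimhan and Ramanan \cite{NR}. The proof of Theorem \ref{thm:class} averages radial gauges over their centres, a device also used in \cite{CFH}. It selects scales in the spirit of Shen \cite{Shen}, and uses a form of Hedberg's inequality \cite{Hed} and of the random projection of Hardt and Lin \cite{HaL}. Homotopy classes on generic skeleta are due to White \cite{Whi}; see also \cite{SU,BN,HL}. For maps, the counterpart of \eqref{eq:crit1}--\eqref{eq:crit2} is found in \cite{DK,DVS}, and chains with coefficients in a homotopy group are used in \cite{PaR}.

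\medskip
Section \ref{sec:prelim} fixes the definitions. Section \ref{sec:class} proves Theorem \ref{thm:class} and weak compactness. Section \ref{sec:top} defines the topology of weak bundles, proves Theorems \ref{thm:critical} and \ref{thm:main}, and gives the examples. Two lemmas on maps from a disc are proved in the appendix.

\section{Preliminaries}\label{sec:prelim}
\subsection{Sobolev bundles and connections}
A Sobolev pair is given by a finite cover $\{U_\alpha\}$ of $M$ by balls, a cocycle $g_{\alpha\beta}\in W^{1,n}(U_\alpha\cap U_\beta;G)$, and $\mathfrak g$-valued $1$-forms $A_\alpha\in L^n$ with $dA_\alpha\in L^{n/2}$ and
\[
A_\beta=g_{\alpha\beta}^{-1}dg_{\alpha\beta}+g_{\alpha\beta}^{-1}A_\alpha g_{\alpha\beta}.
\]
This includes smooth pairs, and $W^{2,n/2}$ bundles with $W^{1,n/2}$ connections. The transition maps between local Coulomb gauges of $A$ are continuous, and $[P_A]$ is the class of the bundle they define. By \cite[Theorems 8 and 16, Proposition 25]{Sil1}, \emph{$P$ is $W^{1,n}$ gauge equivalent to a smooth bundle in the class $[P_A]$.} On that bundle $A$ differs from a smooth connection by a form $b\in L^n$ with $db\in L^{n/2}$ locally. Mollifying $b$ gives smooth connections $A_j$ with
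\begin{equation}\label{eq:smooth}
A_j\to A\ \text{ in }L^n,\qquad F_{A_j}\to F_A\ \text{ in }L^{n/2}.
\end{equation}

In any dimension $j$, we let $\psi$ be a smooth even probability density supported in the unit ball, and we write $\psi_r=r^{-j}\psi(\cdot/r)$. Other kernels are rescaled in the same way.

\subsection{Classifying maps and weak pairs}
Let $N=2n+d$ and
\[
V=\{w\in\R^{N\times d}:w^Tw=1\},\qquad \cB=V/G .
\]
The Stiefel manifold $V$ is $(2n-1)$-connected. We give $\cB$ the quotient of the Hilbert--Schmidt metric and embed it isometrically in a Euclidean space. The $G$-bundle $V\to\cB$ carries the connection $\omega=\operatorname{pr}_{\mathfrak g}(w^Tdw)$. We identify the fibre of its adjoint bundle at $b=[w]$ with $w\mathfrak gw^T\subset\mathfrak{so}(N)$, and let $\Pi(b)$ be the orthogonal projection onto this subspace. Since $[\mathfrak g^\perp,\mathfrak g]\subset\mathfrak g^\perp$, the covariant derivative of $\omega$ on the adjoint bundle is $\Pi\,d$.

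An \emph{embedding} of $P$ is a fibrewise linear isometric map $\iota:E\to\R^N$ of class $W^{1,q}$. Equivalently, it is a family $w_\alpha\in W^{1,q}(U_\alpha;V)$ with $w_\beta=w_\alpha g_{\alpha\beta}$. It \emph{represents} $(P,A)$ by the globally defined objects
\[
u=[w_\alpha]:M\to\cB,\qquad a=w_\alpha(A_\alpha-w_\alpha^*\omega)w_\alpha^T .
\]
Splitting $dw_\alpha$ into its horizontal and vertical parts gives, in Hilbert--Schmidt norms,
\begin{equation}\label{eq:split}
|\nabla_A\iota|^2=|dw_\alpha-w_\alpha A_\alpha|^2=|du|^2+|a|^2 .
\end{equation}
The curvature $w_\alpha F_{A_\alpha}w_\alpha^T$ equals $u^*F_\omega+\Pi(u)da+a\wedge a$. Since $\Pi(u)a=a$, this is
\begin{equation}\label{eq:curv}
F(u,a):=u^*F_\omega+da-d(\Pi\circ u)\wedge a+a\wedge a .
\end{equation}
Curvatures are always measured with the given inner product on $\mathfrak g$.

\begin{definition}[Weak pairs and convergence]
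A \emph{weak pair} consists of a map $u\in W^{1,q}(M;\cB)$ and an $\mathfrak{so}(N)$-valued $1$-form $a\in L^q$ with $\Pi(u)a=a$, such that the distribution $F(u,a)$ lies in $L^{q/2}$. We regard it as the bundle $P^\infty=u^*V$ with connection $A^\infty=u^*\omega+a$ and curvature $F_{A^\infty}=F(u,a)$. Sobolev pairs \emph{converge} to it if they have representations $(u^\nu,a^\nu)$ with
\[
u^\nu\rightharpoonup u\text{ in }W^{1,q},\qquad a^\nu\rightharpoonup a\text{ in }L^q,\qquad F(u^\nu,a^\nu)\rightharpoonup F(u,a)\text{ in }L^{q/2}.
\]
Convergence to a Sobolev pair means convergence to a representation of it.
\end{definition}

Two maps in $W^{1,q}(M;\cB)$ are \emph{gauge equivalent} if they are the two projections of a map in $W^{1,q}(M;(V\times V)/G)$. Two embeddings $\iota,\iota'$ of one bundle give such a map, namely $[w_\alpha,w'_\alpha]$, and its gradient is at most $|\nabla_A\iota|+|\nabla_A\iota'|$. By \eqref{eq:split} and weak compactness, any two limit bundles of a given sequence are therefore gauge equivalent.

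\subsection{Bundles over spheres}
Let $P$ be a bundle over an $m$-dimensional complex $X$, let $x$ be an interior point of an $m$-cell, and let $Q$ be a bundle over $S^m$. Collapsing the boundary of a small ball around $x$ gives a map $X\to X\vee S^m$. We identify the fibres of $P$ and $Q$ at the wedge point and denote the pulled back bundle by $P\#_xQ$. Its class depends only on the connected component of the identification. So it is unique if $G$ is connected, and there are finitely many possibilities in general. An identity involving $\#$ means that it holds for one of them.

\begin{lemma}\label{lem:sphere}
Let $j\ge3$. Then $e_j(G)>0$, and for each $\Lambda$ only finitely many bundles over $S^j$ satisfy $\cE_j(Q)\le\Lambda$.
\end{lemma}
\begin{proof}
By the energy gap theorem (see \cite[Theorem 3]{Sil1}), a smooth bundle over $S^j$ with a connection of sufficiently small energy is flat, hence trivial. Next, $Q$ and its connections reduce to the identity component $G_0$, so $Q$ is given by an element of the finitely generated group $\pi_j(BG_0)$. As $H^*(BG_0;\R)$ is a polynomial algebra, the Hurewicz map $\pi_j(BG_0)\otimes\R\to H_j(BG_0;\R)$ is injective. The coordinates of the image of $Q$ are characteristic numbers, which the Chern--Weil formula bounds by $C\cE_j(Q)$.
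\end{proof}

\section{Classifying maps controlled by the curvature}\label{sec:class}
\subsection{A pointwise estimate}
We first map $E$ locally into a Hilbert space. Let $\mathcal M$ denote the Hardy--Littlewood maximal operator.

\begin{lemma}\label{lem:frame}
Let $E$ be a smooth Euclidean bundle of rank $d$ over $\overline B_3\subset\R^n$ with a smooth metric connection $A$. There are a Hilbert space $H$ and a fibrewise linear $C^1$ map $\Phi:E|_{B_1}\to H$ such that
\[
c|e|\le|\Phi(x)e|\le C|e|,\qquad |\nabla_A\Phi(x)|^2\le C\big(1+\mathcal M(|F_A|\mathbf 1_{B_3})(x)\big),
\]
where $c,C>0$ depend only on $n$ and $d$.
\end{lemma}
\begin{proof}
\textbf{Step 1: Potentials.} Let $f=1+|F_A|\mathbf 1_{B_3}$, $\gamma(z)=(1+|z|^2)^{-n}$, and
\[
f_s=\gamma_s*f,\qquad f^*=\sup_{s>0}f_s,\qquad I(x,r)=\int_0^rf_s(x)\,ds,\qquad \phi(x,r)=\int_0^rsf_s(x)\,ds .
\]
Then $c\le f_s\le f^*\le C\mathcal Mf$. Since $|\nabla\gamma|\le n\gamma$, we have $|\nabla f_s|\le nf_s/s$ and $|\nabla_x\phi|\le nI$. Also $\partial_r(I^2)=2If_r\le2f^*\partial_r\phi$. Hence
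\begin{equation}\label{eq:hedberg}
I^2\le2f^*\phi,\qquad cr^2\le2\phi\le f^*r^2 .
\end{equation}

\textbf{Step 2: One scale.} Let $T(y,x):E_x\to E_y$ be parallel transport along the segment. In the radial gauge centred at $y$ we have $T(y,x)=1$ and
$A(x)=\int_0^1sF_A(y+s(x-y))(x-y,\cdot)\,ds$. Evaluating this form at $x$, and integrating it along $[x,z]$, gives
\begin{align}
|\nabla_{A,x}T(y,x)|&\le C|x-y|\int_0^1f(x+s(y-x))\,ds,\label{eq:hol1}\\
|T(z,y)T(y,x)-T(z,x)|&\le C\int_{\triangle(x,y,z)}f\,d\cH^2.\label{eq:hol2}
\end{align}
For $x\in B_1$ and $r<1$ define $\Phi_r(x):E_x\to L^2(B_3;E)$ by
\[
(\Phi_r(x)e)(z)=r^{n/2}\int\psi_r(z-y)\,\psi_r(y-x)\,T(z,y)T(y,x)e\,dy .
\]
This section is supported in $B_{2r}(x)$ and bounded by $Cr^{-n/2}|e|$. By \eqref{eq:hol1} and $\psi\le C\gamma$,
\[
\int\psi_r(y-x)|\nabla_{A,x}T(y,x)|\,dy\le Cr\int_0^1f_{rs}(x)\,ds=CI(x,r).
\]
Therefore
\begin{equation}\label{eq:onescale}
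|\Phi_r(x)|\le C,\qquad|\nabla_A\Phi_r(x)|\le C\big(r^{-1}+I(x,r)\big).
\end{equation}

For a lower bound, write $y=x+r\xi$ and $z=y+r\zeta$, where $\xi,\zeta$ are independent with density $\psi$. The triangle consists of the points $x+r(s\xi+s'\zeta)$, $0\le s'\le s\le1$, with area element at most $r^2ds\,ds'$. For fixed $s,s'$, the vector $r(s\xi+s'\zeta)$ has density at most $C\gamma_{rs}$. So the right side of \eqref{eq:hol2} has expectation at most $Cr^2\int_0^1sf_{rs}(x)\,ds=C\phi(x,r)$. For $|e|=1$ we obtain
\[
\int\langle(\Phi_r(x)e)(z),T(z,x)e\rangle\,dz\ge r^{n/2}\big(1-C\phi(x,r)\big).
\]
By the Cauchy--Schwarz inequality on $B_{2r}(x)$ and by \eqref{eq:hedberg}, there is $\varepsilon=\varepsilon(n,d)>0$ such that
\begin{equation}\label{eq:lower}
\phi(x,r)\le\varepsilon\quad\Longrightarrow\quad r<1\ \text{ and }\ |\Phi_r(x)e|\ge c|e| .
\end{equation}

\textbf{Step 3: Superposition of scales.} Fix $\eta\in C_c^\infty(\varepsilon/2,\varepsilon)$ with $\int\eta^2=1$, and put
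\[
\chi(x,r)=\eta(\phi(x,r))\,r\sqrt{f_r(x)} .
\]
As $r$ runs over $(0,\infty)$, the function $\phi(x,r)$ increases from $0$ to $\infty$, and $\chi^2\,dr/r=\eta(\phi)^2d\phi$. Thus $\int\chi^2\,dr/r=1$. Define
\[
\Phi(x)e=\big(\chi(x,r)\Phi_r(x)e\big)_{0<r<1}\in H:=L^2\big(dr/r;L^2(B_3;E)\big).
\]
Since $f$ is bounded, $r$ stays away from $0$ on the support of $\chi$, so $\Phi$ is $C^1$. The two-sided bound on $\Phi$ follows from \eqref{eq:onescale} and \eqref{eq:lower}. Where $\varepsilon/2\le\phi\le\varepsilon$, the inequalities \eqref{eq:hedberg} give $(r^{-1}+I)^2\le Cf^*$. Using the gradient bounds of Step 1 and \eqref{eq:onescale}, we conclude that
\[
|\nabla_A\Phi(x)|^2\le C\int_{\{\varepsilon/2\le\phi\le\varepsilon\}}(r^{-1}+I)^2\,r^2f_r\,\frac{dr}{r}\le Cf^*(x)\int_{\varepsilon/2}^{\varepsilon}d\phi .\qedhere
\]
\end{proof}

\subsection{Reduction to finite dimensions}
\begin{proof}[Proof of Theorem \ref{thm:class}]
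By \eqref{eq:smooth} we may assume that the pair is smooth. Apply Lemma \ref{lem:frame} in finitely many fixed charts and form the direct sum $\Phi=\bigoplus\zeta_\alpha\Phi_\alpha$, where the $\zeta_\alpha$ are cutoffs with $\sum\zeta_\alpha^2=1$. Since $q/2>1$, the maximal theorem gives
\begin{equation}\label{eq:global}
|\Phi e|\ge c|e|,\qquad\int_M|\nabla_A\Phi|^q\le C\big(1+YM_{q/2}(A)\big).
\end{equation}
The set $\{\Phi e:|e|=1\}$ is compact. Project orthogonally onto the span of a finite $c/2$-net of it, and then approximate in $C^1$. In this way we may assume that $H$ is finite dimensional and $\Phi$ is smooth, with \eqref{eq:global} still valid.

Let $X:H\to\R^N$ be a matrix with independent standard Gaussian entries. The set $\{(e,X):e\in E,\ |e|=1,\ X\Phi e=0\}$ is a manifold of dimension $n+d-1+N(\dim H-1)<N\dim H$. So, almost surely, $X\Phi$ is injective on every fibre, and
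\[
\iota=X\Phi\,\big((X\Phi)^*X\Phi\big)^{-1/2}
\]
is a smooth embedding. The map $Y\mapsto Y(Y^TY)^{-1/2}$ is equivariant under orthogonal matrices. The singular value decomposition shows that its derivative is bounded by $1/\sigma(Y)$, where $\sigma$ is the least singular value. Hence $|\nabla_A\iota|\le|X\nabla_A\Phi|/\sigma(X\Phi)$.

Fix $x$. By the polar decomposition of $\Phi(x)$, we have $\sigma(X\Phi(x))\ge c\,\sigma(Y)$, where $Y$ is a standard Gaussian $N\times d$ matrix. Now $\sigma(Y)^{-2}\le\operatorname{tr}(Y^TY)^{-1}=\sum_id_i^{-2}$, where $d_i$ is the distance from the $i$-th column to the span of the others. Each $d_i$ is distributed as the length of a standard Gaussian vector in dimension $N-d+1=2n+1>2q$. Thus $\mathbb E\,\sigma(Y)^{-2q}<\infty$. Moreover $\mathbb E|X\nabla_A\Phi|^{2q}\le C|\nabla_A\Phi|^{2q}$, with $C$ independent of $\dim H$. By the Cauchy--Schwarz inequality,
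\[
\mathbb E|\nabla_A\iota(x)|^q\le C|\nabla_A\Phi(x)|^q .
\]
Integrating over $M$ and using \eqref{eq:global}, we find an $X$ for which the required estimate holds.
\end{proof}

\subsection{Weak compactness}
\begin{proposition}\label{prop:compact}
Every sequence of Sobolev pairs with bounded $YM_{q/2}$ has a subsequence which converges to a weak pair.
\end{proposition}
\begin{proof}
Theorem \ref{thm:class} and \eqref{eq:split} give representations bounded in $W^{1,q}\times L^q$. Along a subsequence they converge weakly to some $(u,a)$, and $u^\nu\to u$ almost everywhere. Then $\Pi(u)a=a$. By \eqref{eq:curv}, the forms $da^\nu$ are bounded in $L^{q/2}$, hence precompact in $W^{-1,q/2}$. They are also bounded in $W^{-1,q}$ with $q>2$, hence precompact in $W^{-1,2}$. By the div--curl lemma \cite{Mur}, the wedge product of any two of the scalar $1$-forms making up $a^\nu$ and $du^\nu$ converges to the product of the limits, in distributions and so weakly in $L^{q/2}$. The coefficients of these products in \eqref{eq:curv} are smooth functions of $u^\nu$, which converge boundedly almost everywhere. Therefore $F(u^\nu,a^\nu)\rightharpoonup F(u,a)$ in $L^{q/2}$.
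\end{proof}

\section{Topology of weak bundles}\label{sec:top}
\subsection{Definition of the topology}\label{sec:def}
Embed $M$ in $\R^L$, and put $\kappa=L-m\ge1$. Let $\pi:U\to M$ be the projection of a thin tubular neighbourhood. A secant approximation of a smooth triangulation gives a rectilinear complex $K\subset U$ such that $\pi\circ t:K\to M$ is a smooth triangulation for every rigid motion $t$ close to the identity \cite[Chapter II]{Mun}. We let the rotation part and the translation part of $t$ vary in small balls, so that $tK$ stays in a compact set $U_0\subset U$. Set $M^m_t=\pi(tK^m)$. A property holds for \emph{generic} $t$ if, for almost every rotation, it holds for almost every translation. Whether two continuous bundles over $M$ are isomorphic over $M_t^m$ does not depend on $t$, by homotopy invariance.

Let $u\in W^{1,q}(M;\cB)$, $v=u\circ\pi$ and $v_h=\psi_h*v$. For generic $t$,
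\begin{equation}\label{eq:vmo}
\lim_{h\to0}\ \sup_{y\in tK^m}\ h^{-\kappa}\int_{B_{2h}(y)}|dv|^m=0 .
\end{equation}
Indeed, if $Y$ is a linear $m$-plane, this holds on $y'+Y$ whenever $y'\in Y^\perp$ is a Lebesgue point of the $L^1(Y)$-valued function $y'\mapsto(\mathbf 1_U|dv|^m)(y'+\cdot)$.

By \eqref{eq:vmo} and the Poincar\'e inequality, $\dist(v_h,\cB)$ and $h|dv_h|$ tend to zero uniformly on $tK^m$. For small $h$, the nearest point projection $\bar v_h:tK^m\to\cB$ of $v_h$ is therefore defined, and its homotopy class is independent of $h$.

\begin{definition}
The class of the weak bundle $P^\infty=u^*V$ over $M^m_t\cong tK^m$ is the isomorphism class $[P^\infty]_t$ of $\bar v_h^*V$ for small $h$.
\end{definition}

If $u$ is smooth, this is the class of the restriction of $u^*V$.

\subsection{Compatibility with the Coulomb class}
\begin{proposition}\label{prop:compat}
\begin{itemize}
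\item[(i)] Gauge equivalent weak bundles have the same class for generic $t$.
\item[(ii)] If $(u,a)$ represents a Sobolev pair $(P,A)$, then $[u^*V]_t$ is the restriction of $[P_A]$ for generic $t$.
\item[(iii)] If $q=n$, every weak pair represents a Sobolev pair.
\end{itemize}
\end{proposition}
\begin{proof}
(i) Let $p_1,p_2:(V\times V)/G\to\cB$ be the projections, and let $u_i=p_i\circ\hat u$. Apply the construction above to $\hat u$, with target $(V\times V)/G$, and call the resulting continuous map $\hat v_h$. By \eqref{eq:vmo} and the Poincar\'e inequality, $p_i\circ\hat v_h$ is uniformly close on $tK^m$ to the map constructed from $u_i$, hence homotopic to it. Both $p_1^*V$ and $p_2^*V$ are isomorphic to the bundle $V\times V$.

(ii) After a gauge change, $P$ is a smooth bundle in the class $[P_A]$. Then $u$ is gauge equivalent to the map defined by a smooth embedding of $P$, and (i) applies.

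(iii) Choose smooth maps $u_j\to u$ in $W^{1,n}(M;\cB)$ \cite{SU}. Since $|u_j^*F_\omega|\le C|du_j|^2$, there is a finite cover by balls $U_\alpha$ on which these curvatures are uniformly small in $L^{n/2}$. Uhlenbeck's gauges \cite{Uhl} are lifts $w_{j,\alpha}:U_\alpha\to V$ of $u_j$ for which $w_{j,\alpha}^*\omega$ is bounded in $L^n$. They are thus bounded in $W^{1,n}$, and subconverge to lifts $w_\alpha$ of $u$. Put $g_{\alpha\beta}=w_\alpha^Tw_\beta$ and $A_\alpha=w_\alpha^*\omega+w_\alpha^Taw_\alpha\in L^n$. By \eqref{eq:curv} we have $da\in L^{n/2}$, so $dA_\alpha\in L^{n/2}$.
\end{proof}

\begin{remark}
The map $u$ in (ii) depends only on an embedding of $P$. So $[P_A]$ does not depend on $A$, contrary to what is suggested in \cite[Remark 22]{Sil1}. This is consistent with \cite{Shev,Iso1}, where a class is attached to the bundle alone.
\end{remark}

\subsection{Charges of random discs}
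Let $\D$ be the closed unit ball of $\R^m$. Simplices and cubes are identified with $\D$ by bi-Lipschitz maps. Fix $\delta>0$ such that all balls of radius at most $4\delta$ in $\cB$ are strongly convex.

A continuous map $f:\D\to\cB$ is \emph{tame} if $\diam f(\partial\D)<\delta$. Then $f(\partial\D)$ lies in a convex ball $O$. A section of $V$ over $O$ trivializes $f^*V$ over $\partial\D$, and so defines a bundle over $\D/\partial\D=S^m$. Its isomorphism class is the \emph{charge} of $f$. It is classified by the sphere formed by $f$ and any filling of $f|_{\partial\D}$ in $O$. In particular it is independent of the choices, and invariant under homotopies which keep $\partial\D$ in $O$. We call $f$ \emph{neutral} if it is tame with trivial charge. As $V$ is $m$-connected, a neutral map is homotopic relative to $\partial\D$ to a map into $O$.

The next two lemmas are proved in Appendix \ref{app}.

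\begin{lemma}[Small energy]\label{lem:small}
There is $\varepsilon_0>0$ such that a Lipschitz map $f:\D\to\cB$ with
$\int_\D|df|^m+\int_{\partial\D}|d(f|_{\partial\D})|^m\le\varepsilon_0$ is neutral and satisfies $\diam f(\partial\D)<\delta/4$.
\end{lemma}

\begin{lemma}[Cost of a charge]\label{lem:cost}
Let $m\ge3$, and let $(f,a)$ be a smooth representation of a pair near $\D$, with curvature $F$. If
$\beta=\int_{\partial\D}(|df|^m+|a|^m+|F|^{m/2})$ is small enough, then $f$ is tame and its charge $Q$ satisfies
\[
\cE_m(Q)\le\int_\D|F|^{m/2}+C\sqrt\beta .
\]
\end{lemma}

Call a random map into a Euclidean space \emph{$R$-spread} if its value at each point has a probability density bounded by $R$.

\begin{lemma}\label{lem:random}
Let $v$ be a smooth map from a Euclidean ball $B$ to $\cB$, and let $\Omega\subset B$ be open.
\begin{itemize}
\item[(i)] If $\ell:\D\to\Omega$ is $R$-spread and $s$-Lipschitz, then $v\circ\ell$ satisfies the conclusion of Lemma \ref{lem:small}, except with probability at most $CRs^m\int_\Omega|dv|^m$.
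\item[(ii)] Let $k\ge1$ be an integer and $b\in\cB$. Let $\ell_0,\ell_1:\D\to B$ be random continuous maps whose boundary values are joined by an $R$-spread, $R$-Lipschitz homotopy $H:\partial\D\times[0,1/k]\to\Omega$. Then $v\circ\ell_0$ and $v\circ\ell_1$ are tame and have the same charge, except with probability at most
\[
C_R\Big(\frac1k\int_\Omega|dv|^m+k^{m-1}\big|\{y\in\Omega:\dist(v(y),b)\ge\delta/5\}\big|\Big).
\]
\end{itemize}
\end{lemma}
\begin{proof}
Part (i) follows from Fubini's theorem and Markov's inequality. For (ii), identify $\D$ with the unit cube, and tile $\partial\D\times[0,1/k]$ by $2mk^{m-1}$ cubes of side $1/k$. Apply (i) to each of them. Outside an event of the stated probability, $v\circ H$ satisfies the conclusion of Lemma \ref{lem:small} on every cube and maps every vertex within $\delta/5$ of $b$. The boundaries of all the cubes are then mapped into the ball $O$ of radius $9\delta/20$ around $b$. In particular both $v\circ\ell_i$ are tame. Since $B$ is convex, the maps $v\circ\ell_0$, $v\circ\ell_1$ and $v\circ H$ extend together over $\D\times[0,1/k]$. This remains true after we deform $v\circ H$ into $O$ on each cube, relative to its boundary. The new extension is a homotopy from $v\circ\ell_0$ to $v\circ\ell_1$ which keeps $\partial\D$ in $O$.
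\end{proof}

Part (i) is linear in the energy. Part (ii) improves it for small energies, and this will rule out any diffuse loss of topology.

\begin{lemma}[Superlinear bound]\label{lem:super}
Let $\Delta\subset B_1\subset\R^L$ be an $m$-simplex. There is a bounded nondecreasing function $\varpi\ge0$ with $\varpi(0+)=0$ such that, for every smooth $v:B_4\to\cB$,
\[
\big|\{y\in B_1:v|_{y+\Delta}\text{ is not neutral}\}\big|\le\varpi(\sigma)\,\sigma,\qquad\text{where }\sigma=\int_{B_4}|dv|^m .
\]
\end{lemma}
\begin{proof}
Let $\mathcal N$ be the set of $y\in B_2$ for which $v|_{y+\Delta}$ is not neutral. Lemma \ref{lem:random}(i) gives $|\mathcal N|\le C\sigma$. Since $m<L$, the Sobolev--Poincar\'e inequality gives $b\in\cB$ with $|\{\dist(v,b)\ge\delta/5\}|\le C\sigma^{L/\kappa}$.

Fix $k$, and suppose that $\sigma$ is so small that $|\mathcal N|\le\frac12|B_{1/k}|$. Choose $y\in B_1$ and $\xi\in B_{1/k}$ uniformly and independently. Given $y$, we have $y+\xi\notin\mathcal N$ with probability at least $\frac12$. Apply Lemma \ref{lem:random}(ii) to the translation from $y+\Delta$ to $y+\xi+\Delta$. It gives
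\[
\tfrac12\,\mathbb P(y\in\mathcal N)\le\mathbb P(y\in\mathcal N,\ y+\xi\notin\mathcal N)\le C\big(k^{-1}+k^{m-1}\sigma^{m/\kappa}\big)\sigma .
\]
As $k$ is arbitrary, $|\mathcal N\cap B_1|/\sigma\to0$ as $\sigma\to0$, uniformly in $v$.
\end{proof}

\subsection{Bubbles at concentration points}\label{sec:bubbles}
Consider a sequence as in Theorem \ref{thm:main}. We replace $P^\nu$ by a smooth bundle in the class $[P^\nu_{A^\nu}]$, and $A^\nu$ by a smooth connection within $1/\nu$ of it in the sense of \eqref{eq:smooth}. This affects neither the limit pair nor $\mu$. By Theorem \ref{thm:class} and the proof of Proposition \ref{prop:compact}, we may assume that smooth representations $(u^\nu,a^\nu)$ converge to a weak pair $(u,a)$, that $\mu$ exists, and that
\[
\rho^\nu dx:=\big(|du^\nu|^m+|a^\nu|^m+|F_{A^\nu}|^{m/2}\big)dx\rightharpoonup\lambda
\]
as measures. In this subsection we assume $q=m$.

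Let $\lambda_{x,h}(Y)=h^{m-n}\lambda(\exp_x(hY))$ for bounded $Y\subset T_xM$, and define $\mu_{x,h}$ likewise. We call $x$ \emph{planar} if there is a linear $(n-m)$-plane $W_x\subset T_xM$ such that, as $h\to0$,
\[
\lambda_{x,h}\rightharpoonup c\,\cH^{n-m}\res W_x,\qquad\mu_{x,h}\rightharpoonup\theta(x)\,\cH^{n-m}\res W_x
\]
for some $c>0$ and $\theta(x)\ge0$. The planar points form a Borel set, on which $W_x$ and $\theta(x)$ are Borel functions. For $m=n$ they are the atoms of $\lambda$.

A \emph{probe} at a planar point $x$ consists of
\begin{itemize}
\item a Lipschitz map $\ell:\D\to T_xM$ with $d_\ell:=\dist(\ell(\partial\D),W_x)>0$;
\item for small $h$, random maps $\ell_h:\D\to T_xM$ with $|\ell_h-\ell|\le d_\ell/2$, which are $R$-spread and $R$-Lipschitz for some $R$ independent of $h$.
\end{itemize}
Orient $W_x^\perp$, and use the orientation to identify $W_x^\perp\cup\{\infty\}$ with $S^m$. The \emph{linking number} of the probe is the degree of the normal component $\ell^\perp:\partial\D\to W_x^\perp\setminus\{0\}$. When applied to a probe, the words tame, neutral and charge refer to the map $z\mapsto u^\nu(\exp_x(h\ell_h(z)))$. An event depending on $h$ and $\nu$ is \emph{almost certain} if
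$\lim_{h\to0}\limsup_{\nu\to\infty}\mathbb P(\text{it fails})=0$.

\begin{proposition}\label{prop:bubble}
After passing to a subsequence, there is a Borel family of bundles $Q_x$ over $W_x^\perp\cup\{\infty\}$, indexed by the planar points, such that $\cE_m(Q_x)\le\theta(x)$ and the following holds. Every probe at $x$ of linking number $0$ is almost certainly neutral. Every probe at $x$ of linking number $1$ is almost certainly tame with charge $Q_x$.
\end{proposition}
\begin{proof}
\textbf{Step 1: Comparing two probes.} We claim that two independent probes $\ell_h,\ell'_h$ with the same linking number are almost certainly tame with the same charge. By Hopf's theorem, the directions of $\ell^\perp$ and $\ell'^\perp$ on $\partial\D$ are joined by a Lipschitz homotopy. Interpolating the lengths and the $W_x$-components linearly, we obtain a Lipschitz homotopy $H_0$ from $\ell|_{\partial\D}$ to $\ell'|_{\partial\D}$ with $|H_0^\perp(\cdot,s)|\ge(1-s)d_\ell+sd_{\ell'}$. Put
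\[
H=H_0+(1-s)(\ell_h-\ell)+s(\ell'_h-\ell').
\]
This homotopy is uniformly Lipschitz and, by independence, uniformly spread. It takes values in a fixed product $\Omega$ of a ball in $W_x$ and an annulus in $W_x^\perp$, with $\overline\Omega\cap W_x=\emptyset$. For $v=u^\nu(\exp_x(h\,\cdot))$ we have
\[
\limsup_{\nu\to\infty}\int_\Omega|dv|^m\le C\lambda_{x,h}(\overline\Omega)\to0\qquad\text{as }h\to0 .
\]
As $\Omega$ is connected, the Poincar\'e inequality gives $b\in\cB$ with $\int_\Omega\dist(v,b)^m\le C\int_\Omega|dv|^m$. The claim follows from Lemma \ref{lem:random}(ii) with $k=1$. Comparison with a probe made of constant maps settles the case of linking number $0$.

\textbf{Step 2: The energy bound.} By Lemma \ref{lem:sphere}, the set $\mathcal Q=\{Q:\cE_m(Q)\le\theta(x)\}$ is finite, and there is $\theta'>\theta(x)$ such that $\cE_m$ takes no value in $(\theta(x),\theta']$. Let $e:\R^m\to W_x^\perp$ be an oriented isometry. Consider the probe $\ell'_h(z)=ez+\xi$, where $\xi$ is uniform in the product of the balls of radius $1/4$ in $W_x$ and in $W_x^\perp$. Call the first ball $B'$, and let $B''$ be the ball of radius $2$ in $W_x^\perp$.

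Pull $(u^\nu,a^\nu)$ back to $\D$ by this probe, and use the notation of Lemma \ref{lem:cost}. By Fubini's theorem, as $h\to0$,
\[
\limsup_{\nu\to\infty}\mathbb E\int_\D|F|^{m/2}\le(1+o(1))\,\frac{\mu_{x,h}(\overline{B'\times B''})}{\cH^{n-m}(B')}\to\theta(x).
\]
Also $\limsup_\nu\mathbb E\beta\to0$, because the boundary of the probe stays away from $W_x$. By Lemma \ref{lem:cost} and Markov's inequality, this probe is tame with charge in $\mathcal Q$ with probability at least $1-\theta(x)/\theta'-o(1)$. This is bounded away from zero.

Now take any probe $\ell_h$ of linking number $1$, independent of $\ell'_h$. The product of the probability that $\ell_h$ fails to be tame with charge in $\mathcal Q$ and the probability that $\ell'_h$ succeeds tends to zero, by Step 1. So $\ell_h$ almost certainly has its charge in $\mathcal Q$.

\textbf{Step 3: Choice of the subsequence.} Let $\mathcal F$ be the manifold of triples $(y,e',r)$, where $y\in M$, the map $e':\R^m\to T_yM$ is a linear isometry, and $0<r<1$. For each of the countably many bundles $Q$ over $S^m$, the triples for which $z\mapsto u^\nu(\exp_y(re'z))$ is tame with charge $Q$ form an open set. Pass to a subsequence along which, for every $Q$, the indicator functions of these sets converge weakly-$*$ in $L^\infty(\mathcal F)$.

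Given $(x,e,h)\in\mathcal F$ with $h$ small, choose $y$ uniformly in $B_{h/10}(x)$, choose $e'$ uniformly among the isometries within $1/10$ of the parallel transport of $e$, and choose $r$ uniformly in $[h,11h/10]$. The probability that the corresponding disc is tame with charge $Q$ has a limit $p_Q(x,e,h)$ as $\nu\to\infty$. The function $p_Q$ is continuous, since the density of $(y,e',r)$ depends continuously on $(x,e,h)$ in $L^1(\mathcal F)$.

If $x$ is planar and $e$ is as in Step 2, these random discs form a probe with $\ell=e$. Steps 1 and 2, applied to two independent copies of it, give
\[
\sum_{Q\in\mathcal Q}p_Q(x,e,h)^2\to1\qquad\text{as }h\to0.
\]
Since $\sum_Qp_Q\le1$, for each small $h$ exactly one $Q$ has $p_Q>1/2$, and it belongs to $\mathcal Q$. By continuity it does not depend on $h$; call it $Q_x$. It is characterized by $p_{Q_x}(x,e,h)\to1$, so it depends on $(x,e)$ in a Borel way. By Step 1, every probe of linking number $1$ almost certainly has charge $Q_x$. Composing probes with a reflection of $\D$ shows that $Q_x$, as a bundle over $W_x^\perp\cup\{\infty\}$, does not depend on the orientation.
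\end{proof}

\subsection{Topology in the limit}
\begin{proof}[Proof of Theorem \ref{thm:main}]
We continue with the sequence of Section \ref{sec:bubbles}, and write $v^\nu=u^\nu\circ\pi$ and $v=u\circ\pi$. For subsets of $\R^L$, the symbol $|\cdot|$ means outer Lebesgue measure.

\textbf{Step 1: The set $S$.} If $q>m$, let $S=\emptyset$. If $q=m$, let $S$ be the set of planar points at which $Q_x$ is nontrivial. At each point of $S$, the measure $\mu$ has a tangent plane with multiplicity $\theta(x)\ge\cE_m(Q_x)\ge e_m(G)>0$. Hence $\mu\ge\theta\,\cH^{n-m}\res S$, and $S$ is countably $\cH^{n-m}$-rectifiable \cite[Theorems 2.56 and 2.83]{AFP}. Weak lower semicontinuity gives $\mu\ge|F_{A^\infty}|^{m/2}dx$. These two lower bounds are mutually singular, so \eqref{eq:energy} follows.

\textbf{Step 2: Decomposition of the concentration set.} Let $\tilde\lambda$ be the limit of $(\rho^\nu\circ\pi)\,dy$ on $U$, and define $\tilde\mu$ similarly. In coordinates in which $\pi$ is a linear projection, $\tilde\lambda$ is a smooth positive multiple of the product of $\lambda$ with Lebesgue measure. So $\tilde\lambda$ has a $\kappa$-dimensional tangent plane at $y$ exactly when $\lambda$ has an $(n-m)$-dimensional one at $\pi y$, and the same holds for $\tilde\mu$ and $\mu$. When $\pi y$ is planar we write $\tilde W_y=(d\pi_y)^{-1}W_{\pi y}$. Put
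\[
\tilde S=\pi^{-1}S,\qquad\Sigma=\Big\{y\in U:\limsup_{h\to0}h^{-\kappa}\tilde\lambda(B_h(y))>0\Big\}.
\]
The density of $\tilde\lambda$ is bounded below on $\tilde S$. Thus $\tilde S\subset\Sigma$ and $\cH^\kappa\res\tilde S\le C\tilde\lambda$.

The set $\Sigma$ is $\sigma$-finite for $\cH^\kappa$. If $q>m$, then $\tilde\lambda$ is absolutely continuous, so $\tilde\lambda(\Sigma)=0$, and we put $\Sigma_1=\Sigma_2=\emptyset$. If $q=m$, split $\Sigma$ into a Borel set $\Sigma_1$, covered by countably many $C^1$ submanifolds of dimension $\kappa$, and a purely unrectifiable set $\Sigma_2$. At $\cH^\kappa$-almost every point of such a submanifold, the blow-ups of a Radon measure converge to a multiple of $\cH^\kappa$ on the tangent plane, by differentiation of measures. After moving an $\cH^\kappa$-null set to $\Sigma_2$, we may therefore assume that $\pi y$ is planar for all $y\in\Sigma_1$.

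By the Besicovitch--Federer theorem \cite[Theorem 18.1]{Mat}, the projection of $\Sigma_2$ onto almost every $\kappa$-plane is null. So, for almost every rotation, almost every translate of the rotated $K^m$ misses $\Sigma_2$. Fix such a rotation, call the rotated complex $K$ again, and denote the translation by $\tau$.

Freudenthal's subdivision \cite{Fre} tiles each $m$-simplex of $K$ by $k^m$ simplices of the form $y+h\Delta$, with $h=c/k$. Here $\Delta$ belongs to a finite family of simplices in $B_1$, independent of $k$, each having $0$ as a vertex. From now on $h$ takes only these values. We call any such $D=y+h\Delta$ a \emph{cell}, with \emph{base point} $y$. A cell is \emph{correct} for $\nu$ if one of the following holds:
\begin{itemize}
\item $D\cap\tilde S=\emptyset$ and $v^\nu|_D$ is neutral;
\item $D\cap\tilde S$ is a single interior point $z$, the cell is transversal to $\tilde W_z$, and $v^\nu|_D$ is tame with charge $Q_{\pi z}$.
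\end{itemize}
In the second case, $d\pi_z$ followed by orthogonal projection identifies the plane of $D$ with $W_{\pi z}^\perp$. Let $\cI_h^\nu$ be the set of base points of incorrect cells. Projection along $\Delta$ shows that, for $X$ contained in a ball of radius $6h$,
\begin{equation}\label{eq:hit}
|\{y:(y+h\Delta)\cap X\neq\emptyset\}|\le Ch^m\cH^\kappa(X).
\end{equation}

\textbf{Step 3: Cells near the rectifiable part.} We claim that, for $\cH^\kappa$-almost every $z\in\Sigma_1$,
\begin{equation}\label{eq:local}
\lim_{h\to0}\limsup_{\nu\to\infty}h^{-L}|\cI_h^\nu\cap B_{5h}(z)|=0 .
\end{equation}
It suffices to treat one $\Delta$. Up to a null set, partition $\Sigma_1$ into countably many Borel sets $Y$ with the following properties. Each $Y$ lies in a $C^1$ submanifold $Y'$ of finite measure, whose tangent plane at $y\in Y$ is $\tilde W_y$. It is either contained in $\tilde S$ or disjoint from it. Finally, either $\Delta$ is transversal to no $\tilde W_y$ with $y\in Y$, or it is transversal to all of them and $Q_{\pi y}$, transported to $\Delta/\partial\Delta$, is independent of $y\in Y$.

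The set $X=(\tilde S\cup Y')\setminus Y$ has finite $\cH^\kappa$ measure, so it has density zero at almost every $z\in Y$. Fix such a $z$. By \eqref{eq:hit}, we may disregard the cells which meet $X$. Any other cell $D$ satisfies $D\cap\tilde S=D\cap Y'\subset Y$ if $Y\subset\tilde S$, and $D\cap\tilde S=\emptyset$ otherwise.

For almost every $y_0\in B_5$, the set $y_0+\partial\Delta$ misses $\tilde W_z$. Let $y'$ be uniform in a sufficiently small ball around such a $y_0$, and consider the cells $z+h(y'+\Delta)$. The maps $h^{-1}\exp_{\pi z}^{-1}\pi(z+h\,\cdot)$ converge locally in $C^1$ to the surjection $d\pi_z$. Hence the images of these cells form a probe at $\pi z$. There are two cases.
\begin{itemize}
\item The simplex $y_0+\Delta$ misses $\tilde W_z$. Then the linking number is $0$, and the cells miss $Y'$ for small $h$.
\item It meets $\tilde W_z$, necessarily transversally and at one interior point. Then the linking number is $1$ for a suitable orientation, and for small $h$ the cells meet $Y'$ in exactly one point, which is interior.
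\end{itemize}
Recall that $Q_{\pi z}$ is trivial if $z\notin\tilde S$. In both cases, Proposition \ref{prop:bubble} shows that the cell is almost certainly correct. Finitely many of the small balls cover $B_5$ up to arbitrarily small measure. This proves \eqref{eq:local}. We move the exceptional null set to $\Sigma_2$; almost every translate of $K^m$ still misses $\Sigma_2$.

\textbf{Step 4: All cells are correct.} We show that
\begin{equation}\label{eq:allcells}
\lim_{h\to0}\limsup_{\nu\to\infty}\big|\{\tau:\text{some cell of }K^m+\tau\text{ is incorrect for }\nu\}\big|=0 .
\end{equation}
Let $\varepsilon>0$. By inner regularity and Egorov's theorem, there are compact sets $Z\subset\Sigma_2$ and $\Gamma\subset\Sigma_1$ such that
\[
\tilde\lambda\big(\Sigma\setminus(Z\cup\Gamma)\big)<\varepsilon,
\]
the set $\Gamma$ lies in finitely many compact pieces of $C^1$ submanifolds of dimension $\kappa$, and \eqref{eq:local} holds uniformly on $\Gamma$. Let $U_h=\{y\in U_0:\dist(y,Z)>5h\}$, and let $\{y_i\}$ be a maximal $h$-separated subset of $U_h$. The balls $B_h(y_i)$ cover $U_h$. The closed balls $B^i=\overline B_{4h}(y_i)$ have bounded overlap and miss $Z$.

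At most $C_\Gamma h^{-\kappa}$ of the $B^i$ meet $\Gamma$. Since $m+\kappa=L$, the uniformity in \eqref{eq:local} shows that their total contribution to $\limsup_\nu h^{-m}|\cI^\nu_h\cap U_h|$ tends to zero with $h$.

For the other balls, we use that an incorrect cell either is not neutral or meets $\tilde S$. Lemma \ref{lem:super}, after rescaling, and \eqref{eq:hit} give
\[
\limsup_{\nu\to\infty}h^{-m}|\cI_h^\nu\cap B_h(y_i)|\le C\varpi\big(Ch^{-\kappa}\tilde\lambda(B^i)\big)\tilde\lambda(B^i)+C\tilde\lambda(\tilde S\cap B^i).
\]
The sum over these balls is at most
\[
C\int_{U\setminus(Z\cup\Gamma)}\varpi\big(Ch^{-\kappa}\tilde\lambda(B_{9h}(z))\big)\,d\tilde\lambda(z)+C\varepsilon .
\]
The integrand is bounded, and tends to zero outside $\Sigma$. By dominated convergence,
\[
\limsup_{h\to0}\limsup_{\nu\to\infty}h^{-m}|\cI_h^\nu\cap U_h|\le C\varepsilon,
\]
with $C$ independent of $\varepsilon$. There are $Ch^{-m}$ cells in $K^m$. So the same bound holds for the measure of the set of $\tau$ for which some base point lies in $\cI^\nu_h\cap U_h$. Finally, the sets $\{\tau:\dist(K^m+\tau,Z)\le5h\}$ decrease to a null set, because $Z$ is a compact subset of $\Sigma_2$. This proves \eqref{eq:allcells}.

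\textbf{Step 5: Comparison with the limit.} Fix $\delta'>0$ such that points of $\cB$ at Euclidean distance less than $2\delta'$ have geodesic distance less than $\delta$. The set of $\tau$ for which $|v^\nu-v_h|\ge\delta'$ at some base point of $K^m+\tau$ has measure at most
\[
Ch^{-m}\int_{U_0}|v^\nu-v_h|^m\ \xrightarrow[\nu\to\infty]{}\ Ch^{-m}\int_{U_0}|v-v_h|^m .
\]
The last quantity tends to zero with $h$, since $v\in W^{1,m}$ and $\psi$ is even. Combine this with \eqref{eq:vmo} and \eqref{eq:allcells}. If $h$ is small and then $\nu$ is large, the following hold for $\tau$ outside a set of arbitrarily small measure:
\begin{itemize}
\item $\bar v_h$ represents $[P^\infty]_t$ and has oscillation less than $\delta$ on each cell;
\item $\dist(v^\nu,\bar v_h)<\delta$ at each base point;
\item each cell is correct for $\nu$.
\end{itemize}
For a cell $D$ with base point $y$, both $v^\nu(\partial D)$ and $\bar v_h(D)$ then lie in the convex ball of radius $2\delta$ around $\bar v_h(y)$. Join $v^\nu$ to $\bar v_h$ along shortest geodesics on the union of the cell boundaries, and extend this homotopy over each cell. The charges do not change. The resulting map agrees with $\bar v_h$ on each $\partial D$, and the sphere which the two maps form on $D$ classifies the charge of $v^\nu|_D$. Pulling back $V$, we get
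\begin{equation}\label{eq:nu}
P^\nu|_{M^m_t}=[P^\infty]_t\mathop{\#}_{x\in S\cap M^m_t}Q_x,
\end{equation}
where the intersection is finite and transversal. So the set of $\tau$ for which \eqref{eq:nu} fails has measure tending to zero as $\nu\to\infty$.

\textbf{Step 6: Conclusion.} It follows that, for almost every $\tau$, the identity \eqref{eq:nu} holds for infinitely many $\nu$. Fix one such $\tau$. The right side of \eqref{eq:nu} stands for finitely many classes. Along a further subsequence, the $P^\nu$ are therefore all isomorphic over the $m$-skeleton. This proves (i). Steps 2 to 5 apply to this subsequence, with the same $S$ and $Q_x$, for almost every rotation. Thus for generic $t$ the identity \eqref{eq:nu} holds for some $\nu$, hence for all $\nu$. This gives (ii) and \eqref{eq:top}. If $\cH^{n-m}(S)=0$, then $\cH^\kappa(\tilde S)=0$ and a generic skeleton misses $S$, which gives the last assertion of (iii).
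\end{proof}

\begin{proof}[Proof of the first part of Theorem \ref{thm:critical}]
Take $q=n$ in Theorem \ref{thm:main}. Then $M^n_t=M$, the set $S$ is finite, and Proposition \ref{prop:compat} identifies the limit with a Sobolev pair of class $[P^\infty_{A^\infty}]=[P^\infty]_t$.
\end{proof}

\begin{remark}\label{rem:coulomb}
For $q=n$ our limit is the one obtained from Coulomb gauges. Every point of $M$, with finitely many exceptions, has a closed ball around it whose $\mu$-measure is below Uhlenbeck's constant. In Coulomb gauges on this ball, the forms $A^\nu$ are bounded in $W^{1,n/2}$, and the lifts $w^\nu$ are bounded in $W^{1,n}$ by \eqref{eq:split}. If $w$ is a weak limit of the $w^\nu$, then along a subsequence
\[
A^\nu=(w^\nu)^*\omega+(w^\nu)^Ta^\nu w^\nu\rightharpoonup w^*\omega+w^Taw\qquad\text{in }W^{1,n/2}.
\]
The limit is the local form of $A^\infty$ in the gauge $w$. Under equiintegrability there are no exceptional points, and $(P^\infty,A^\infty)$ is the limit constructed in \cite[Theorem 32]{Sil1}.
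\end{remark}

\subsection{Optimality}\label{sec:sharp}
We use two observations. First, a smooth connection on a $j$-manifold can be made trivial on a ball $B_r$ by multiplying its local form by a cutoff equal to $1$ outside $B_{2r}$. The new curvature is $O(1/r)$ on $B_{2r}$. So, as $r\to0$, the connection converges in $L^j$ and its curvature converges in $L^{j/2}$. By conformal invariance, $\cE_j(Q)$ is therefore approached by connections which are trivial outside arbitrarily small balls.

Second, let $Y\subset M$ be a closed submanifold of codimension at least two, possibly a finite set. Suppose that pairs of bounded energy are identified over $M\setminus Y$ with a smooth bundle $P\to M$, and that $A^\nu\to A$ in $L^q_{\rm loc}(M\setminus Y)$, where $(P,A)$ is a Sobolev pair. The embeddings of Theorem \ref{thm:class} subconverge weakly in $W^{1,q}_{\rm loc}(M\setminus Y)$ to a map $\iota$ with $\nabla_A\iota\in L^q(M)$. Since $Y$ is removable, $\iota$ is an embedding of $P$. Hence a subsequence of the pairs converges to $(P,A)$.

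\begin{proof}[Proof of the converse in Theorem \ref{thm:critical}]
We may assume that $P^\infty$ is smooth. Approximate $A^\infty$ as in \eqref{eq:smooth} by smooth connections which are trivial on shrinking balls around the $x_i$. In normal coordinates, insert into the $i$-th ball a connection on $Q_i$ which is trivial outside a still smaller ball and whose energy tends to $\cE_n(Q_i)$. The resulting bundles satisfy \eqref{eq:crit1}, and $\mu$ equals the right side of \eqref{eq:crit2}. By the second observation, a subsequence converges to $(P^\infty,A^\infty)$.
\end{proof}

\begin{proposition}\label{prop:sharp}
Let $j$ be an integer with $q\le j\le n$, and let $Q$ be a nontrivial bundle over $S^j$. Let $P$ be its pullback to $M=S^j\times\mathbb T^{n-j}$, and let $Y=\{\mathrm{pt}\}\times\mathbb T^{n-j}$. Then $P$ is nontrivial over the $j$-skeleton, but it carries smooth connections which converge to the product connection on the trivial bundle, with
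\[
\mu=\cE_j(Q)\,\cH^{n-j}\res Y\quad\text{if }q=j,\qquad\mu=0\quad\text{if }q<j .
\]
\end{proposition}
\begin{proof}
The first claim holds because $S^j\times\{\mathrm{pt}\}$ can be deformed into the $j$-skeleton. Pull back to $M$ a minimizing sequence for $\cE_j(Q)$ which is trivial outside shrinking balls around the point. The second observation identifies the limit. The formula for $\mu$ is immediate when $q=j$, and follows from H\"older's inequality when $q<j$.
\end{proof}

If $e_m(G)$ is finite, it is attained by some $Q$, by Lemma \ref{lem:sphere}. The case $q=j$ then shows that topology can be lost with density exactly $e_m(G)$. The case $q<j$ shows that topology above dimension $m$ can be lost even when the energy tends to zero.

\begin{remark}[The exponent $q=2$]
Let $G=SO(2)$ and $M=S^2\times\mathbb T^{n-2}$. Take $A=\frac12\zeta J\,d\varphi$, where $J$ is rotation by a right angle and $\varphi$ is the longitude. Let $\zeta$ be a function of the latitude which increases from $0$ near each pole to $1$ at distance $\varepsilon$ from it. Then $\int|F_A|$ is independent of $\varepsilon$. On a parallel at distance $s>\varepsilon$ from the nearer pole, the holonomy is $-1$. Along this parallel, every embedding therefore has $\int|\nabla_A\iota|\ge2$, and so $\int|\nabla_A\iota|^2\ge c/s$. Hence $\int_M|\nabla_A\iota|^2\ge c\log(1/\varepsilon)$. Thus Theorem \ref{thm:class} and Proposition \ref{prop:compact} both fail for $q=2$.
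\end{remark}

\begin{appendices}
\section{Maps from a disc}\label{app}
\begin{proof}[Proof of Lemma \ref{lem:small}]
Since $m>\dim\partial\D$, Morrey's inequality gives $\diam f(\partial\D)\le C\varepsilon_0^{1/m}$. In normal coordinates centred at a point of $f(\partial\D)$, the cone $z\mapsto|z|f(z/|z|)$ fills $f|_{\partial\D}$ with $m$-energy at most $C\varepsilon_0$. Together with $f$, it forms a Lipschitz map $g:S^m\to\cB$ with $\int|dg|^m\le C\varepsilon_0$. By the Poincar\'e inequality, the averages of $g$ over geodesic balls of any radius $r\in(0,\pi]$ lie within $C\varepsilon_0^{1/m}$ of $\cB$. For small $\varepsilon_0$, their projections to $\cB$ form a homotopy from $g$ to a constant, as in \cite{SU,BN}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:cost}]
Tameness follows from Morrey's inequality. Choose a section $s$ of $V$ over a convex ball containing $f(\partial\D)$, with derivative bounded in terms of $\cB$ only. In the gauge $s\circ f$ near $\partial\D$, the connection form $\alpha$ satisfies
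\[
|\alpha|\le C(|df|+|a|),\qquad|d\alpha|\le C(|F|+|\alpha|^2).
\]
Let $\alpha_0$ be the pullback of $\alpha|_{\partial\D}$ by $z\mapsto z/|z|$. Outside $\D$, continue the connection by $(2-|z|)_+\alpha_0$. Its curvature there is at most $C(|\alpha_0|+|\alpha_0|^2+|d\alpha_0|)$ and vanishes for $|z|\ge2$. For $\beta\le1$, the added energy is thus at most $C\sqrt\beta$.

We have obtained a connection on the smooth bundle $Q$ over $\R^m\cup\{\infty\}$. Its local forms are bounded, and so are their exterior derivatives, because the tangential parts agree along $\partial\D$. Mollifying as in \eqref{eq:smooth}, and using conformal invariance, we get the stated inequality.
\end{proof}
\end{appendices}

\end{document}
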